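\documentclass[a4paper,12pt]{amsart}
\usepackage[margin=2.3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{te}{Theorem}[section]
\newtheorem{cor}[te]{Corollary}
\newtheorem{p}[te]{Proposition}
\newtheorem{lemma}[te]{Lemma}
\newtheorem*{mte}{Main Theorem}
\theoremstyle{definition}
\newtheorem{de}[te]{Definition}
\newtheorem*{open}{Open problem}
\theoremstyle{remark}
\newtheorem{ex}[te]{Example}
\numberwithin{equation}{section}

\newcommand{\zz}{\mathbb{Z}}
\newcommand{\rr}{\mathbb{R}}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{How near almost commuting permutations are to commuting permutations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that $k\geqslant 2$ permutations which commute up to $\delta$ in the normalized Hamming distance are within $O(\delta^{1/k})$ of $k$ commuting permutations. This rate is optimal and closes the gap left by Becker and Mosheiff. It improves to $\delta^{1/2}$ for permutations of large degree, and to $\delta^{k/(3k-2)}$ if points may be added. These two rates are optimal as well.
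\end{abstract}

\maketitle

\section{Introduction}

Once almost commuting matrices of some kind are known to be close to commuting ones, the next question is how close. In the operator norm, the qualitative statement fails for pairs of unitaries \cite{Voi} and holds for pairs of self-adjoint matrices \cite{Lin}. In the second case the optimal bound is the square root of the norm of the commutator \cite{KS}.

For permutations with the normalized Hamming distance $d_H$, the study of stability goes back to Glebsky and Rivera \cite{GR}. Arzhantseva and P\u aunescu \cite{AP} proved that $k$ almost commuting (even) permutations are near commuting (even) permutations. Their ultraproduct argument gives no rate, nor does its extension to other amenable groups in \cite{BLT}. Becker and Mosheiff \cite{BM} showed that an error $\delta$ can be corrected by a perturbation of size $O(\delta^{1/D(k)})$, where $D(k)$ grows exponentially with $k$, and that a perturbation of order $\delta^{1/k}$ may be necessary. They posed the problem of closing this gap. To our knowledge their bounds have not been improved; see the recent account in \cite{Br}.

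We solve this problem, and we find the rate in two further regimes.

\begin{mte}
For every $k\geqslant 2$ there are $\kappa,\gamma>0$ with the following property. Let $0<\delta\leqslant 1$, and let $p_1,\ldots,p_k\in Sym(n)$ satisfy $d_H(p_ip_l,p_lp_i)\leqslant\delta$ for all $i,l$.
\begin{enumerate}[(i)]
\item There are commuting $q_1,\ldots,q_k\in Sym(n)$ with $d_H(p_i,q_i)\leqslant\kappa\,\delta^{1/k}$ for all $i$.
\item There are commuting $q_1,\ldots,q_k\in Sym(n)$ with $d_H(p_i,q_i)\leqslant\kappa\,(\delta^{1/2}+n^{-\gamma})$ for all $i$.
\item There are $n'\geqslant n$ and commuting $q_1,\ldots,q_k\in Sym(n')$ such that, for all $i$,
\[
(n'-n)+|\{x\leqslant n: p_ix\neq q_ix\}|\leqslant\kappa\,\delta^{k/(3k-2)}\,n.
\]
\end{enumerate}
If the $p_i$ are even, the $q_i$ can be taken even. In each of the three statements the power of $\delta$ is optimal up to a constant factor.
\end{mte}

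By (i), the degree of polynomial stability of $\zz^k$, in the sense of \cite{BM}, is exactly $k$. By (ii), the dependence of the exponent on $k$ disappears once $n$ exceeds a power of $1/\delta$. Part (iii) concerns flexible stability, introduced by Becker and Lubotzky \cite{BL}. For amenable groups this notion is equivalent to stability \cite[Lemma 3.2]{Io}, but we see that the two rates differ for $\zz^k$ when $k\geqslant 3$.

Our proof rests on one inequality, Theorem \ref{thm:radius}. Let $\rho(y)$ be the largest radius up to which the permutations behave like an action of $\zz^k$ around the point $y$. Then it suffices to change $O(\sum_y 1/(1+\rho(y)))$ values to make them commute. As in \cite{BM}, we cut the set into tiles and close each tile up into an action. The tiles of \cite{BM} come from reduced lattice bases and are placed in the manner of Ornstein and Weiss. Ours are built from images of boxes parallel to the coordinate axes, and their size is proportional to $\rho$, as in a Whitney decomposition. Tiles of different sizes and with different stabilizers then fit together, and nothing is lost where they meet. Parts (ii) and (iii) also use a local form of the majority arguments of \cite{BLR,BC}.

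The same inequality covers all finitely generated abelian groups.

\begin{te}[Corollary \ref{cor:abelian} and Example \ref{ex:point}]\label{thm:abelian}
Let $G$ be a finitely generated abelian group of torsion-free rank $d$. The stability rate of $G$ in permutations is of order exactly $\delta^{1/d}$ if $d\geqslant 2$, and is $O(\delta)$ if $d\leqslant 1$.
\end{te}

We do not optimize the constants. Our proof gives $\gamma=1/(4k^2+2k+1)$, and $\gamma$ cannot exceed $1/k$ when $k\geqslant3$, by Example \ref{ex:point}.

\begin{open}
What is the best value of $\gamma$? Can $\kappa$ be taken polynomial in $k$?
\end{open}

\section{Graphs and charts}

Fix $k\geqslant 2$. We write $a\lesssim b$ if $a$ is at most $b$ times a constant depending only on $k$, and the word \emph{bounded} has the same meaning. We write $a\asymp b$ if $a\lesssim b\lesssim a$. Let $e_1,\ldots,e_k$ be the standard basis of $\zz^k$, let $\|\cdot\|$ be the maximum norm, and put $B_r=\{v\in\zz^k:\|v\|\leqslant r\}$. A \emph{box} is a product of intervals of integers.

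For $p,q\in Sym(n)$ let $d_H(p,q)=\frac1n|\{x:px\neq qx\}|$. This distance is bi-invariant.

\subsection{The cost of a graph}

\begin{de}
A \emph{graph} is a finite set $Y$ with $k$ partially defined injections $p_1,\ldots,p_k$ of $Y$ into itself. It is \emph{complete} if the $p_i$ are permutations, and \emph{exact} if they are commuting permutations.
\end{de}

Subsets of a graph are graphs, by restriction. So are finite subsets of a quotient of $\zz^k$, with $p_i$ the translation by $e_i$. We denote by $\partial Y$ the number of pairs $(y,i)$ for which $p_iy$ is not defined in $Y$, and by $\sqcup$ the disjoint union of graphs.

A bijection $\phi\colon Y\to Y'$ \emph{breaks} the pair $(y,i)$ if $\phi(p_iy)\neq p_i\phi(y)$, where two undefined values count as equal. Let $\dist(Y,Y')$ be the least number of pairs broken by a bijection. It satisfies the triangle inequality and is subadditive under $\sqcup$.

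\begin{de}
The \emph{cost} $c(Y)$ is the minimum of $\dist(Y,P)$ over exact graphs $P$ with $|P|=|Y|$.
\end{de}

For a complete graph on $n$ points, $c(Y)/n$ is the minimum of $\sum_i d_H(p_i,q_i)$ over commuting tuples $(q_i)$. For disjoint subsets $S,S'$ of a graph we clearly have
\begin{equation}\label{eq:cost}
\partial S\leqslant c(S)\leqslant k|S|,\qquad c(S\cup S')\leqslant c(S)+c(S').
\end{equation}

\subsection{The flatness radius}

A map $\phi$ from a box to $Y$ is \emph{equivariant} if $p_i\phi(v)=\phi(v+e_i)$ whenever $v$ and $v+e_i$ are in the box. As the $p_i$ are injective, two equivariant maps on a box which agree at one point agree everywhere. We refer to this as \emph{uniqueness}.

\begin{de}
The \emph{flatness radius} $\rho(y)\in\{0,1,\ldots,\infty\}$ is the supremum of the integers $r$ for which there is an equivariant map $B_r\to Y$ sending $0$ to $y$. We write this map as $v\mapsto y+v$. We put $\nu(r)=|\{y:\rho(y)\leqslant r\}|$. For $r\leqslant\rho(y)$, let $H(y,r)$ be the subgroup of $\zz^k$ generated by $\{v\in B_r:y+v=y\}$.
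\end{de}

By uniqueness, $(y+v)+w=y+(v+w)$ whenever both sides are defined, and $y\mapsto y+v$ is injective on its domain. Also $\rho(y+v)\geqslant\rho(y)-\|v\|$. We use these facts without further mention.

We need the Steinitz lemma \cite{GS}: finitely many vectors in $\rr^k$ of norm at most $r$ and with sum zero can be ordered so that all partial sums have norm at most $kr$.

\begin{lemma}\label{lem:chart}
Let $\rho(y)\geqslant 2kr$, and let $u,u'\in B_{2kr}$ with $\|u-u'\|\leqslant r$. Then $y+u=y+u'$ if and only if $u-u'\in H(y,r)$.
\end{lemma}
\begin{proof}
Put $h=u-u'$. The maps $w\mapsto y+w$ and $w\mapsto y+(w+h)$ are equivariant on the box $B_{2kr}\cap(B_{2kr}-h)$, which contains $0$ and $u'$. Hence
\begin{equation}\label{eq:shift}
y+u=y+u'\iff y+h=y.
\end{equation}
It remains to show that $y+h=y$ for $h\in H(y,r)\cap B_r$. By \eqref{eq:shift} the generating set of $H(y,r)$ is symmetric, so $h=h_1+\cdots+h_m$ with $h_a\in B_r$ and $y+h_a=y$. Apply the Steinitz lemma to $h_1,\ldots,h_m,-h$, and rotate the order so that $-h$ comes last. All partial sums now lie in $B_{2kr}$. By \eqref{eq:shift}, consecutive partial sums of $h_1,\ldots,h_m$ give the same point of $Y$.
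\end{proof}

In particular, for even $r$, the graph $y+B_{r/2-1}$ is isomorphic to the image of $B_{r/2-1}$ in $\zz^k/H(y,r)$.

\begin{lemma}\label{lem:growth}
For integers $1\leqslant s\leqslant r$ we have $\nu(r)\lesssim(r/s)^k\nu(s)$.
\end{lemma}
\begin{proof}
Let $s<\rho(y)=t\leqslant r$. We claim that $\rho(y+v)\leqslant 1$ for some $v\in B_t$. Suppose not. For $w\in B_{t+1}$ let $\bar w\in B_t$ be obtained by truncating the coordinates, and put $\phi(w)=(y+\bar w)+(w-\bar w)$. If $w'=w+e_i\in B_{t+1}$, then $\bar w'$ is $\bar w$ or $\bar w+e_i$. In both cases $\phi(w')=(y+\bar w)+(w'-\bar w)=p_i\phi(w)$. So $\phi$ is equivariant, contradicting $\rho(y)=t$.

There are at least $s^k$ vectors $v'\in B_t$ with $\|v'-v\|\leqslant s-1$, and each has $\rho(y+v')\leqslant s$. Counting the pairs $(y,v')$ gives $s^k(\nu(r)-\nu(s))\leqslant|B_r|\,\nu(s)$.
\end{proof}

\section{Cells}

For the rest of the paper we fix
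\[
K=2^{k+2}k,\qquad M=8K,\qquad L=2kM^2,\qquad r_j=M^j\quad(j\geqslant 0).
\]
In this section $H$ is any subgroup of $\zz^k$ and $A=\zz^k/H$. Let $b(r)$ be the size of the image of $B_r$ in $A$. For positive integers $\lambda$ and $r$, the box $B_{\lambda r}$ is a union of $\lambda^k$ translates of $B_r$, so $b(\lambda r)\leqslant\lambda^kb(r)$.

Let $H_j$ be the subgroup generated by $H\cap B_{r_j}$, and let $V_j$ be its real span. Put $V_{-1}=0$. We choose sets $\{1,\ldots,k\}=I_{-1}\supseteq I_0\supseteq I_1\supseteq\cdots$ such that $\rr^k=V_j\oplus\rr^{I_j}$ and the projection $\pi_j$ onto $\rr^{I_j}$ along $V_j$ has norm at most $2^k$.

To do so, pass from $V_{j-1}$ to $V_j$ one dimension at a time. Suppose that $\rr^k=V\oplus\rr^I$, and that $V'\supset V$ has one more dimension. Take $w$ spanning $V'\cap\rr^I$, and remove from $I$ an index $i$ with $|w_i|$ maximal. The new projection is the old one followed by $x\mapsto x-x_iw/w_i$, so the norm at most doubles. We make these choices by a fixed rule, so that $I_0,\ldots,I_j$ depend only on $H_j$.

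\begin{de}
Let $Q_j(H)\subseteq\zz^k$ be the box centered at $0$ with half-side $Kr_j$ in the directions of $I_j$, and half-side $Kr_t$ in the directions of $I_{t-1}\setminus I_t$, for $0\leqslant t\leqslant j$. Let $C_j$ be its image in $A$. A \emph{$j$-cell} is a translate of $C_j$. A subset of $A$ has \emph{$j$-complexity at most $N$} if it is obtained from at most $N$ $j$-cells by unions, intersections and differences.
\end{de}

Observe that $Q_j(H)=Q_j(H_j)\subseteq B_{Kr_j}$, and that a $(j+1)$-cell is a union of at most $M^k$ $j$-cells. Call $t\geqslant 1$ a \emph{jump} if $H_t\neq H_{t-1}$.

\begin{lemma}\label{lem:cover}
If $v\in\zz^k$ and $\|\pi_jv\|\leqslant Kr_j/2$, then $v\in Q_j(H)+H_j$. In particular $B_{4r_j}\subseteq Q_j(H)+H_j$. There are at most $2k$ jumps.
\end{lemma}
\begin{proof}
The space $V_t$ has a basis in $H\cap B_{r_t}$, so each of its vectors is within $kr_t$ of $H_t$. Start with $v-\pi_jv\in V_j$. For $t=j,\ldots,0$, write the current vector of $V_t$ as $h_t+w_t$ with $h_t\in H_t$ and $\|w_t\|\leqslant kr_t$, and continue with $w_t-\pi_{t-1}w_t\in V_{t-1}$. We obtain
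\[
v-\sum_{t=0}^jh_t=\pi_jv+\sum_{t=0}^j\pi_{t-1}w_t .
\]
The vector $\pi_{t-1}w_t$ is supported on $I_{t-1}$ and has norm at most $Kr_t/4$. Hence the coordinates of the right side are at most $Kr_t/2$ in absolute value on $I_{t-1}\setminus I_t$, and at most $Kr_j$ on $I_j$. This proves the first assertion. The second follows from $4\cdot2^k\leqslant K/2$.

Suppose $V_t=V_{t-2}$ with $t\geqslant2$. An element of $H_t$ then differs from an element of $H_{t-2}$ by a vector of $H$ of norm at most $kr_{t-2}\leqslant r_{t-1}$. So $t$ is not a jump. Thus every jump $t\geqslant1$ satisfies $\dim V_t>\dim V_{t-2}$, and there are at most $2k$ of them.
\end{proof}

The next proposition is the key step. It allows us to cut cells by other cells.

\begin{p}\label{prop:cells}
If $S\subseteq A$ has $j$-complexity at most $N$, then $c(S)\lesssim b(r_j)/r_j$, with a constant depending only on $k$ and $N$.
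\end{p}
\begin{proof}
In this proof the constants may depend on $N$. For $j\leqslant 1$ the bound follows from $c(S)\leqslant k|S|$. Let $j\geqslant 2$. We argue by induction on the number $a$ of jumps in $\{1,\ldots,j+1\}$, for all $H$, $j$ and $N$ at once. Since $a\leqslant 2k$, the constants stay bounded.

\emph{Case 1: $j+1$ is a jump.} The set $S$ has $(j-1)$-complexity at most $M^kN$, and $\{1,\ldots,j\}$ contains $a-1$ jumps. So $c(S)\lesssim b(r_{j-1})/r_{j-1}\lesssim b(r_j)/r_j$.

\emph{Case 2: $H_{j+1}=H_j$.} Split $S$ into at most $N$ parts, each inside one of the cells, and translate. We may thus assume that $S\subseteq C_j$, and that $S$ is built from cells $x_\alpha+C_j$, with $x_1=0$, which all meet $C_j$. These cells lie in the image of $B_{3Kr_j}$. Since $6Kr_j+1\leqslant r_{j+1}$, the images of $B_{3Kr_j}$ in $\zz^k/H_j$ and in $A$ are isomorphic graphs. So we may also assume that $H=H_j$.

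Let $t\geqslant 0$ be least with $H_t=H$. We have
\begin{equation}\label{eq:small}
c(S')\lesssim b(r_t)/r_t\quad\text{for every $S'\subseteq A$ of bounded $t$-complexity.}
\end{equation}
For $t\leqslant 2$ this follows from $c(S')\leqslant k|S'|$. For $t\geqslant 3$ it follows from Case 1 at level $t-1$, because $t$ is a jump and $\{1,\ldots,t\}$ contains $a$ jumps.

Put $I=I_t=I_j$, $m=|I|$ and $\lambda=r_j/r_t$. The projection $\pi=\pi_t$ is well defined on $A$. If $m=0$, then $C_j=A$ by Lemma \ref{lem:cover}, so $S$ is empty or exact. Let $m\geqslant1$. The group $\Gamma=r_t\zz^I$ embeds in $A$, and
\[
C_j=C_t+\Gamma',\qquad\text{where }\Gamma'=\Gamma\cap B_{K(r_j-r_t)}.
\]
On $C_t$ we have $\|\pi x\|\leqslant\sigma$, where $\sigma=2^kKr_t$. Consequently:
\begin{equation}\label{eq:overlap}
\text{for fixed $x$, a $t$-cell meets only boundedly many of the cells $x+C_t+g$, $g\in\Gamma$.}
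\end{equation}
By Lemma \ref{lem:cover}, $x\in C_t+g$ whenever $g\in\Gamma$ and $\|\pi x-g\|\leqslant r_t$. Hence $A=C_t+\Gamma$, and
\begin{equation}\label{eq:sandwich}
\|\pi x\|\leqslant Kr_j-\sigma\ \Longrightarrow\ x\in C_j\ \Longrightarrow\ \|\pi x\|\leqslant Kr_j+\sigma.
\end{equation}
Order $\Gamma$ lexicographically and put $T=C_t\setminus\bigcup_{g>0}(C_t+g)$. The sets $T+g$, $g\in\Gamma$, partition $A$. By \eqref{eq:overlap}, the set $T$ and all the sets $S\cap(T+g)$ have bounded $t$-complexity.

For $i\in I$, call an element of $r_t\zz$ \emph{$i$-critical} if it is within $2\sigma$ of one of the numbers $(\pi x_\alpha)_i\pm Kr_j$. There are boundedly many $i$-critical elements. The other elements form at most $2N+1$ runs of consecutive elements of $r_t\zz$.

Let $R\subseteq\Gamma$ be a product of such runs, one for each $i\in I$. By \eqref{eq:sandwich}, the set $T+R$ is contained in, or disjoint from, each cell $x_\alpha+C_j$. So it is contained in $S$ or disjoint from $S$. Suppose that it is contained in $S$. Then the runs have $\lesssim\lambda$ elements, and $T+R$ is a transversal of a subgroup $\Lambda$ of finite index in $A$. Identifying $T+R$ with the exact graph $A/\Lambda$ gives $c(T+R)\leqslant\partial(T+R)$. If $x\in T+g$ and $x+e_i\in T+g'$, then $\|g-g'\|\lesssim r_t$. So only $\lesssim\lambda^{m-1}$ of the sets $T+g$, $g\in R$, contribute to $\partial(T+R)$. Each contributes at most $\partial T\leqslant c(T)$. By \eqref{eq:small},
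\[
c(T+R)\lesssim\lambda^{m-1}b(r_t)/r_t.
\]

The rest of $S$ is the union of the sets $S\cap(T+g)$ for which $\|g\|\leqslant Kr_j+2\sigma$ and some coordinate $g_i$ is $i$-critical. There are $\lesssim\lambda^{m-1}$ of these, and \eqref{eq:small} applies to each. Altogether $c(S)\lesssim\lambda^{m-1}b(r_t)/r_t$.

Finally, $|\Gamma'|\geqslant\lambda^m$ and $|C_t|\geqslant b(r_t)$, so \eqref{eq:overlap} gives $\lambda^mb(r_t)\lesssim|C_j|\lesssim b(r_j)$. Therefore $c(S)\lesssim b(r_j)/(\lambda r_t)=b(r_j)/r_j$.
\end{proof}

\section{Tilings}

Let $Y$ be a graph. If $\rho(z)\geqslant Lr_j=2kr_{j+2}$, put $C_j(z)=z+Q_j(H(z,r_j))$. By Lemma \ref{lem:cover}, and Lemma \ref{lem:chart} with $r=r_{j+2}$,
\[
z+B_{4r_j}\subseteq C_j(z)\subseteq z+B_{Kr_j}.
\]

\begin{de}
A \emph{$j$-net} is a set $Z\subseteq Y$ on which $\rho\geqslant Lr_j$, and for which the balls $z+B_{r_j}$, $z\in Z$, are pairwise disjoint. If $\rho\geqslant 2Lr_j$ on $F\subseteq Y$, a \emph{$j$-hull} of $F$ is a set $\bigcup_{z\in Z}C_j(z)$, where $Z$ is a maximal $j$-net in $F$.
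\end{de}

By maximality $F\subseteq Z+B_{2r_j}$. So a $j$-hull $U$ of $F$ satisfies
\begin{equation}\label{eq:hull}
F+B_{r_j}\subseteq U\subseteq F+B_{Kr_j},\qquad\text{and}\qquad\rho\geqslant Lr_j\text{ on }U.
\end{equation}

\begin{lemma}\label{lem:layer}
Let $U$ and $U'$ be hulls of $F$ and $F'$ respectively, each of level $j$ or $j+1$. Then $U\setminus U'$ has a partition into sets $S_a$ with
\[
|S_a|\leqslant|B_{Kr_j}|\qquad\text{and}\qquad\sum_a c(S_a)\lesssim|Y\setminus F'|/r_j.
\]
\end{lemma}
\begin{proof}
Let $z_1,z_2,\ldots$ be a maximal $j$-net in $S=U\setminus U'$. The sets
\[
S_a=\big(S\cap C_j(z_a)\big)\setminus\bigcup_{a'<a}C_j(z_{a'})
\]
partition $S$. The balls $z_a+B_{r_j}$ are pairwise disjoint. They avoid $F'$, because $z_a\notin U'\supseteq F'+B_{r_j}$. So it suffices to show that $c(S_a)\lesssim|z_a+B_{r_j}|/r_j$.

Put $z=z_a$ and $H=H(z,r_{j+2})$. As $3Kr_{j+1}<r_{j+2}/2$, Lemma \ref{lem:chart} identifies the graph $z+B_{3Kr_{j+1}}$ with the image of $B_{3Kr_{j+1}}$ in $A=\zz^k/H$.

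The set $S_a$ is defined using three nets: those of $U$, of $U'$ and of $S$. Let $C_{j'}(z')$, with $j'\in\{j,j+1\}$, come from one of them and meet $C_j(z)$. Then $z'=z+v$ with $\|v\|\leqslant 2Kr_{j+1}$, and $z'+w=z+(v+w)$ for $w\in B_{Kr_{j+1}}$. For $w\in B_{r_{j'}}$ it follows that $z'+w=z'$ if and only if $w\in H$. Thus $H(z',r_{j'})=H_{j'}$, and $C_{j'}(z')$ is identified with a $j'$-cell of $A$.

Within one net the balls $z'+B_{r_j}$ are disjoint. Each has $b(r_j)$ points, and they lie in a set of $b(3Kr_{j+1})\lesssim b(r_j)$ points. So only boundedly many cells meet $C_j(z)$. Hence $S_a$ has bounded $j$-complexity in $A$, and Proposition \ref{prop:cells} applies.
\end{proof}

\begin{te}\label{thm:radius}
Every graph $Y$ satisfies
\[
c(Y)\lesssim\sum_{y\in Y}\frac1{1+\rho(y)}.
\]
\end{te}
\begin{proof}
The points with $\rho=\infty$ form an exact graph with no edges to the other points, so we may discard them. Let $U_j$ be a $j$-hull of $F_j=\{y:\rho(y)\geqslant 2Lr_j\}$. By \eqref{eq:hull} we have $U_{j+1}\subseteq F_j\subseteq U_j$, and $U_j$ is empty for large $j$. So $Y$ is partitioned into $Y\setminus U_0$ and the sets $U_j\setminus U_{j+1}$. By \eqref{eq:cost} and Lemma \ref{lem:layer},
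\[
c(Y)\lesssim\nu(2L)+\sum_{j\geqslant 0}\nu(2Lr_{j+1})/r_j.
\]
Each point $y$ contributes $\lesssim1/(1+\rho(y))$ to the right side.
\end{proof}

\begin{cor}\label{cor:growth}
Let $2\leqslant d\leqslant k$, let $s\geqslant1$ be an integer, and let $\beta>0$. If $\nu(r)\leqslant\beta(r/s)^d$ for all integers $r\geqslant s$, then
\[
c(Y)\lesssim\beta+s^{-1}\beta^{1/d}|Y|^{1-1/d}.
\]
\end{cor}
\begin{proof}
We may assume $\beta\leqslant|Y|$. The sum in Theorem \ref{thm:radius} is at most
\[
\beta+\sum_{a\geqslant0}\frac{\min(|Y|,\,2^{(a+1)d}\beta)}{2^as}.
\]
As $d\geqslant 2$, the terms grow geometrically until $2^a\asymp(|Y|/\beta)^{1/d}$, and decay geometrically afterwards.
\end{proof}

\section{The commutator}

From now on, $X$ is the complete graph on $n$ points given by permutations $p_1,\ldots,p_k$ as in the Main Theorem. For $v\in\zz^k$ put $p^v=p_1^{v_1}\cdots p_k^{v_k}$.

\begin{lemma}\label{lem:count}
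In $X$ we have $\nu(r)\leqslant 2k^2\delta n\cdot|\{p^w:w\in B_{r+1}\}|$.
\end{lemma}
\begin{proof}
Let $W$ be the set of $x$ with $p_ip_l^{\epsilon}x\neq p_l^{\epsilon}p_ix$ for some $i,l$ and $\epsilon=\pm1$. By bi-invariance, $|W|\leqslant2k^2\delta n$. Suppose that $p^wx\notin W$ for all $w\in B_{r+1}$, and let $v\in B_{r+1}$. In $p_ip^vx$, move $p_i$ to the right past the letters $p_l^{\pm1}$ with $l<i$, one at a time. Each exchange takes place at a point $p^wx$ with $w\in B_{r+1}$, so it does not alter the value. Hence $p_ip^vx=p^{v+e_i}x$, and $\rho(x)>r$.
\end{proof}

\begin{te}\label{thm:strict}
We have $c(X)\lesssim\delta^{1/k}n$. That is, part (i) of the Main Theorem holds.
\end{te}
\begin{proof}
By Lemma \ref{lem:count}, we can apply Corollary \ref{cor:growth} with $d=k$, $s=1$ and $\beta\asymp\delta n$.
\end{proof}

The next corollary gives the statement on even permutations.

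\begin{cor}
If the $p_i$ are even and one of the parts (i)--(iii) holds, then it holds with even $q_i$, after increasing $\kappa$ and assuming $\gamma\leqslant1/k$.
\end{cor}
\begin{proof}
We may assume $n\geqslant3$. We may also assume $\delta\geqslant1/n$, as otherwise the $p_i$ commute. If commuting permutations fix two common points, then multiplying the odd ones by the transposition of these points gives commuting even permutations. In (iii) we simply add two fixed points.

In (i) and (ii), delete two points from the exact graph of the $q_i$. The remaining graph has $\nu(r)\leqslant2|B_{r+1}|$, so its cost is $\lesssim n^{1-1/k}$ by Corollary \ref{cor:growth}. Thus we create two common fixed points by moving the $q_i$ a distance $\lesssim n^{-1/k}$, and $n^{-1/k}\leqslant\min(\delta^{1/k},n^{-\gamma})$.
\end{proof}

Now let $G=\zz^d\times\prod_{d<i\leqslant k}\zz/m_i\zz$, presented by the relators $[x_i,x_l]$ and $x_i^{m_i}$ for $i>d$. We allow $m_i=1$, so that $k\geqslant2$. A \emph{$\delta$-solution} is a tuple of permutations on which each relator is within $\delta$ of the identity. The stability rate does not depend on the finite presentation, up to constants \cite[Section 2]{BM}.

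\begin{cor}\label{cor:abelian}
Every $\delta$-solution is within $O(\delta^{1/\max(d,1)})$ of an action of $G$ on the same set, with a constant depending only on $G$.
\end{cor}
\begin{proof}
Let $d\geqslant2$. For $i>d$, make $p_i$ the identity on its cycles of length not dividing $m_i$. The commutators remain $O(\delta)$, and now $\{p^w:w\in B_{r+1}\}$ has $O(r^d)$ elements for $r\geqslant1$. Lemma \ref{lem:count} and Corollary \ref{cor:growth} give commuting $q_i$ within $O(\delta^{1/d})$ of the $p_i$. The set of points moved by some $q_i^{m_i}$, $i>d$, has size $O(\delta^{1/d}n)$ and is invariant under all the $q_l$. Make all the $q_l$ trivial on it.

Let $d\leqslant1$, and let $F$ be the torsion subgroup of $G$. Finite groups are stable with linear rate \cite{GR}, so after a change of size $O(\delta)$ the $p_i$, $i>d$, define an action of $F$. If $d=1$, let $X'$ be the union of the $F$-orbits on which $p_1$ commutes with $F$. It misses $O(\delta n)$ points, and $p_1\colon X'\to p_1X'$ is an isomorphism of $F$-sets. The complements are then isomorphic $F$-sets as well. Redefine $p_1$ outside $X'$ by such an isomorphism.
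\end{proof}

\section{Flexible stability}

For the remaining two parts we first repair the small defects of $X$, up to a given scale $s$. We identify points by a majority vote, as in \cite{BLR,BC}, but we vote only over a box. Exchanging letters one pair at a time gives
\begin{equation}\label{eq:area}
d_H(p^up^v,p^{u+v})\leqslant k^2\|u\|\|v\|\,\delta.
\end{equation}

\begin{p}\label{prop:vote}
For every integer $s\geqslant1$ there are a set $X_s\subseteq X$ and a graph $Y_s$, containing $X_s$ as a subset, with the following properties.
\begin{enumerate}[(a)]
\item In $Y_s$ we have $\rho\geqslant s$ on $X_s$.
\item $|X\setminus X_s|+|Y_s\setminus X_s|\lesssim s^2\delta n$. For all but $\lesssim s^2\delta n$ points $x\in X_s$, each $p_ix$ is the same point of $X_s$ in $X$ and in $Y_s$.
\item Let $x,y\in X_s\cap X_{Ms}$ and $v,w\in B_s$. Then $x+v=y+w$ holds in $Y_s$ if and only if it holds in $Y_{Ms}$.
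\end{enumerate}
\end{p}
\begin{proof}
Put $\theta=M^{-k}/10$. Let $R$ be the set of $x\in X$ for which $p^{u'-u}p^ux\neq p^{u'}x$ holds for a proportion at most $\theta/4^{k+1}$ of the pairs $(u,u')\in B_{4s}^2$. By \eqref{eq:area} and Markov's inequality, $|X\setminus R|\lesssim s^2\delta n$.

For $(x,v),(y,w)\in R\times B_{2s}$, let $\Delta_s$ be the proportion of $u\in B_{2s}$ with $p^{u+v}x\neq p^{u+w}y$. This is a pseudometric. Suppose that the two points are equal for $u$ and different for $u'$. Applying $p^{u'-u}$, we see that $(u+v,u'+v)$ is an exceptional pair for $x$, or $(u+w,u'+w)$ is an exceptional pair for $y$. As $|B_{4s}|\leqslant2^k|B_{2s}|$, we get $\Delta_s(1-\Delta_s)\leqslant\theta/2$. Hence
\begin{equation}\label{eq:gap}
\Delta_s\leqslant\theta\qquad\text{or}\qquad\Delta_s\geqslant1-\theta.
\end{equation}
It follows that $\Delta_s\leqslant\theta$ is an equivalence relation. Denote the classes by $[x,v]$.

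Adding $e_i$ to both $v$ and $w$, within $B_{2s}$, changes $\Delta_s$ by at most $1/5$. So by \eqref{eq:gap} the rule $p_i[x,v]=[x,v+e_i]$, for $v,v+e_i\in B_{2s}$, defines partial injections on the set of classes. The maps $v\mapsto[x,v]$ are equivariant. Since each $p^u$ is a bijection, $x\mapsto[x,0]$ is injective, and we identify $R$ with its image.

For $u\in B_{2s}$, let $E_u$ be the set of $x\in R$ for which $p^ux\notin R$ or $[x,u]\neq[p^ux,0]$. In the second case $p^{w+u}x\neq p^wp^ux$ for most $w\in B_{2s}$. So $|E_u|\lesssim s^2\delta n$, by \eqref{eq:area}. Define
\[
X_s=\{x\in R: x\notin E_u\text{ for at least half of the }u\in B_s\},\qquad Y_s=\{[x,v]:x\in X_s,\ v\in B_s\}.
\]
Then (a) holds, with $x+v=[x,v]$, and $|X\setminus X_s|\lesssim s^2\delta n$. If $x\in X_s\setminus E_{e_i}$ and $p_ix\in X_s$, then $p_ix$ is the same in both graphs.

To finish (b), we bound $|Y_s\setminus R|$. Let $y=[x,v]\notin R$, with $x\in X_s$ and $v\in B_s$. For $u\in B_s$ with $x\notin E_u$, the point $z=p^ux$ satisfies $[z,0]=[x,u]$. By uniqueness $y=[z,v-u]$, and so $z\in E_{v-u}$. Thus $y=[z,w]$ for at least $|B_s|/2$ pairs $(z,w)$ with $w\in B_{2s}$ and $z\in E_w$. There are $\lesssim|B_{2s}|s^2\delta n$ such pairs in all, so $|Y_s\setminus R|\lesssim s^2\delta n$.

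For (c), note that $B_{2s}$ is a proportion at least $M^{-k}$ of $B_{2Ms}$. So $\Delta_{Ms}\leqslant\theta$ implies $\Delta_s\leqslant1/10$, and $\Delta_{Ms}\geqslant1-\theta$ implies $\Delta_s\geqslant9/10$. Now apply \eqref{eq:gap} at both scales.
\end{proof}

\begin{te}
Part (iii) of the Main Theorem holds.
\end{te}
\begin{proof}
Put $\varepsilon=\delta^{k/(3k-2)}$ and $s=\lceil\delta^{-(k-1)/(3k-2)}\rceil$, so that $s^2\delta\asymp\varepsilon$ and $\varepsilon^{1/k}/s\asymp\varepsilon$. The graph $Y=Y_{s+1}$ has $|Y|\lesssim n$ and $\nu(s)\lesssim\varepsilon n$. By Lemma \ref{lem:growth} and Corollary \ref{cor:growth},
\[
c(Y)\lesssim\varepsilon n+\varepsilon^{1/k}n/s\lesssim\varepsilon n.
\]
Choose commuting permutations of $Y$ which realize this cost. Glue $X$ and $Y$ along $X_{s+1}$, and extend these permutations by the identity on $X\setminus X_{s+1}$. By Proposition \ref{prop:vote}(b), we have added $\lesssim\varepsilon n$ points to $X$ and changed $\lesssim\varepsilon n$ values.
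\end{proof}

\section{Permutations of large degree}

We shall show that $X$ can be corrected at cost $\lesssim\delta^{1/2}n$ after adjoining a suitable exact graph. We first explain how to remove that graph again. The following lemma uses the iteration of a bijection due to Garsia and Milne \cite{GM}.

\begin{lemma}\label{lem:cancel}
For complete graphs $Y,Y',P$ with $|Y|=|Y'|$, we have $\dist(Y,Y')\leqslant\dist(Y\sqcup P,Y'\sqcup P)$.
\end{lemma}
\begin{proof}
Let $\phi\colon Y\sqcup P\to Y'\sqcup P$ be a bijection. Starting from $y\in Y$, apply $\phi$ repeatedly until the point lands in $Y'$, say after $t$ steps, and put $\psi(y)=\phi^t(y)$. The trajectories $\{\phi^a(y):0\leqslant a<t\}$ are pairwise disjoint, and $\psi$ is a bijection. Suppose that $\phi$ breaks none of the pairs $(\phi^a(y),i)$, $a<t$. Then $\phi^a(p_iy)=p_i\phi^a(y)$ for $a\leqslant t$, by induction, and so $\psi(p_iy)=p_i\psi(y)$. Hence $\psi$ breaks at most as many pairs as $\phi$.
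\end{proof}

We write $mY$ for the disjoint union of $m$ copies of $Y$.

\begin{lemma}\label{lem:exchange}
Let $\Omega=\zz^k/\Lambda$ and $\Omega'=\zz^k/\Lambda'$ be finite, and suppose that $\Lambda\cap B_r=\Lambda'\cap B_r$ for an integer $r\geqslant0$. Then $\dist(|\Omega'|\,\Omega,\,|\Omega|\,\Omega')\lesssim|\Omega||\Omega'|/(r+1)$.
\end{lemma}
\begin{proof}
We may assume $r\geqslant4$. By symmetry, it suffices to compare two actions on $\Omega\times\Omega'$: the action on the first coordinate and the diagonal action.

Let $\bar B_t$ be the image of $B_t$ in $\Omega$, and put $t_0=\lfloor r/4\rfloor$. As $|\bar B_{2t_0}|\leqslant2^k|\bar B_{t_0}|$, some $t$ with $t_0\leqslant t<2t_0$ satisfies $|\bar B_{t+1}\setminus\bar B_t|\lesssim|\bar B_t|/r$. Following \cite{CKR}, order $\Omega$ uniformly at random, and let $z(x)$ be the first point of $x+\bar B_t$. The probability that $z(x)\neq z(x+e_i)$ is at most $|\bar B_t\triangle(\bar B_t+e_i)|/|\bar B_t|\lesssim1/r$. Fix an order for which this happens for $\lesssim|\Omega|/r$ pairs $(x,i)$.

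Write $x=z(x)+v(x)$ with $v(x)\in B_t$. If $z(x)=z(x+e_i)$, then
\[
v(x+e_i)-v(x)-e_i\in\Lambda\cap B_{2t+1}\subseteq\Lambda'.
\]
So the bijection $(x,x')\mapsto(x,x'+v(x))$ breaks $\lesssim|\Omega||\Omega'|/r$ pairs.
\end{proof}

\begin{p}\label{prop:remove}
Let $P,P'$ be exact graphs whose orbits have at most $m$ points. If $\dist(X\sqcup P,P')\leqslant E$, then $c(X)\lesssim E+m^{4k+2}$.
\end{p}
\begin{proof}
Let $\phi\colon X\sqcup P\to P'$ break at most $E$ pairs. We regard a pair $(y,i)$ as an edge from $y$ to $p_iy$. Let $S(\Lambda,\Lambda')$ be the set of points of $P$ with stabilizer $\Lambda$ whose image under $\phi$ has stabilizer $\Lambda'$.

Let $\Lambda\neq\Lambda'$, and let $h$ be a vector of least norm $r=r(\Lambda,\Lambda')$ lying in exactly one of them. Fix a path of at most $kr$ steps from $0$ to $h$, and follow it in $P$ from a point $y\in S(\Lambda,\Lambda')$. It crosses a broken edge, since otherwise $h$ would fix both or neither of $y$ and $\phi(y)$. Stabilizers are constant on orbits, so the path stays in $S(\Lambda,\Lambda')$ until the first broken edge. For each $a$, a given edge is the $a$-th step of the path for at most one $y$. Hence at least $|S(\Lambda,\Lambda')|/(kr)$ broken edges have an endpoint in $S(\Lambda,\Lambda')$. Summing, we get
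\begin{equation}\label{eq:transport}
\sum_{\Lambda\neq\Lambda'}\frac{|S(\Lambda,\Lambda')|}{r(\Lambda,\Lambda')}\leqslant2kE.
\end{equation}

For all $\Lambda,\Lambda'$, equal or not, round $|S(\Lambda,\Lambda')|$ down to a multiple $w(\Lambda,\Lambda')$ of $[\zz^k:\Lambda][\zz^k:\Lambda']$. Write $P=P_0\sqcup P_1$, where $P_0$ is a union of orbits with exactly $\sum_{\Lambda'}w(\Lambda,\Lambda')$ points of stabilizer $\Lambda$, for each $\Lambda$. In the same way write $P'=P_0'\sqcup P_1'$, using $\sum_\Lambda w(\Lambda,\Lambda')$. Lemma \ref{lem:exchange} and \eqref{eq:transport} give $\dist(P_0,P_0')\lesssim E$. By the Hermite normal form, $\zz^k$ has at most $m^{2k}$ subgroups of index at most $m$. So $|P_1|\leqslant m^{4k+2}$.

We have $|P_1'|=n+|P_1|$. Remove from $P_1'$ orbits of total size between $|P_1|$ and $|P_1|+m$, and add fixed points to obtain an exact graph $Z$ on $n$ points. Then $\dist(P_1',Z\sqcup P_1)\leqslant k(|P_1|+m)$. Therefore $\dist(X\sqcup P,Z\sqcup P)\lesssim E+m^{4k+2}$, and Lemma \ref{lem:cancel} finishes the proof.
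\end{proof}

\begin{te}
Part (ii) of the Main Theorem holds, with $\gamma=1/(4k^2+2k+1)$.
\end{te}
\begin{proof}
Let $J\geqslant0$ be largest with $r_J\leqslant\min(\delta^{-1/2},n^\gamma)$, and put $m=|B_{Kr_J}|$. We write $Y\approx Y'$ \emph{with error $E$} if $\dist(Y\sqcup P,Y'\sqcup P')\leqslant E$ for some exact graphs $P,P'$ whose orbits have at most $m$ points. Errors add along a chain of such relations.

If $S\subseteq Y$, then at most $2\partial S\leqslant2c(S)$ edges join $S$ to its complement. So if $|S|\leqslant m$, then $Y\approx Y\setminus S$ with error $3c(S)$. Let $j\leqslant J$, and let $U,U',F,F'$ be as in Lemma \ref{lem:layer}. Removing the pieces of $U\setminus U'$ and of $U'\setminus U$ one at a time, we get
\begin{equation}\label{eq:compare}
U\approx U\cap U'\approx U'\quad\text{with error}\ \lesssim\big(|Y\setminus F|+|Y\setminus F'|\big)/r_j.
\end{equation}

Apply Proposition \ref{prop:vote} with $s=2Lr_j$, and call the resulting set and graph $X^j$ and $Y^j$. Let $U_j$ be a $j$-hull of $X^j$ in $Y^j$. By property (b), removing single points gives $X\approx U_0$ with error $\lesssim\delta n$. Lemma \ref{lem:layer} with $F'=\emptyset$ gives $U_J\approx\emptyset$ with error $\lesssim|Y^J|/r_J\lesssim n/r_J$.

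Let $j<J$ and $F=X^j\cap X^{j+1}$. By (b), the complements of $F$ in $Y^j$ and in $Y^{j+1}$ have $\lesssim r_j^2\delta n$ points. By (c), the $j$-nets in $F$, and the groups $H(z,r_j)$ for $z\in F$, are the same in the two graphs. So one maximal $j$-net in $F$ defines $j$-hulls $W\subseteq Y^j$ and $W'\subseteq Y^{j+1}$ of $F$. As $Kr_j+1\leqslant2Lr_j$, property (c) also shows that $z+v\mapsto z+v$ is an isomorphism of graphs from $W$ to $W'$. Now \eqref{eq:compare}, used once in each graph, gives
\[
U_j\approx W\cong W'\approx U_{j+1}\quad\text{with error}\ \lesssim r_j\delta n.
\]

Adding the errors, we find that $X\approx\emptyset$ with error $\lesssim r_J\delta n+n/r_J$. By Proposition \ref{prop:remove} and the choice of $J$,
\[
c(X)/n\lesssim r_J\delta+1/r_J+r_J^{4k^2+2k}/n\lesssim\delta^{1/2}+n^{-\gamma}.\qedhere
\]
\end{proof}

\section{Examples showing optimality}

All three lower bounds come from a torus with a hole. For $1\leqslant s\leqslant\ell/2$, let $\mathbb T=(\zz/\ell\zz)^k$ and $X(\ell,s)=\mathbb T\setminus\{0,\ldots,s-1\}^k$. Let $p_i$ be the translation by $e_i$, made to jump over the hole.

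The permutations $p_i$ and $p_l$ preserve the planes parallel to $e_i$ and $e_l$. They commute on the planes which miss the hole. On each of the other $s^{k-2}$ planes, they fail to commute only at $(-1,-1)$, $(-1,s-1)$ and $(s-1,-1)$. So we can take $\delta=3s^{k-2}/(\ell^k-s^k)$.

\begin{lemma}\label{lem:hole}
Suppose that $s^k\leqslant\ell^{k-1}/(8k)$. Let $q_1,\ldots,q_k$ be commuting permutations of a set $X'\supseteq X(\ell,s)$, such that each $q_i$ differs from $p_i$ at no more than $\ell^{k-1}/(4k)$ points of $X(\ell,s)$. Then $|X'|\geqslant\ell^k$.
\end{lemma}
\begin{proof}
Call a pair $(x,i)$, with $x\in\mathbb T$, \emph{good} if $x,x+e_i\in X(\ell,s)$ and $q_ix=x+e_i$. At most $\ell^{k-1}/4+2ks^k\leqslant\ell^{k-1}/2$ pairs are not good. Let $v\in B_{\ell-1}$. A shortest path spelling $v$ takes at most $\ell-1$ steps in each direction. Hence more than half of the points $x\in\mathbb T$ lie in $X(\ell,s)$ and satisfy $q^vx=x+v$.

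Averaging over $v\in\{0,\ldots,\ell-1\}^k$, we find a point $x_0$ whose orbit contains more than half of $\mathbb T$. So every nonzero $v\in B_{\ell-1}$ moves some point of this orbit, and therefore moves all of them. The points $q^vx_0$, $v\in\{0,\ldots,\ell-1\}^k$, are thus distinct.
\end{proof}

\begin{ex}[One missing point]\label{ex:point}
Take $s=1$ and $\ell$ large, so that $n=\ell^k-1$ and $\delta=3/n$. By Lemma \ref{lem:hole}, every commuting tuple in $Sym(n)$ is at distance $\gtrsim1/\ell\asymp\delta^{1/k}$. So (i) is optimal. This recovers the lower bound of \cite{BM}; the device of deleting one point from an action appears in \cite{BL}. Taking $k=d$ and letting the torsion act trivially gives the lower bound in Theorem \ref{thm:abelian}.
\end{ex}

\begin{ex}[A hole too large to fill]
Take $s=\lfloor(\ell^{k-1}/(8k))^{1/k}\rfloor$ and $\ell$ large. Then $\delta\asymp\ell^{-(3k-2)/k}$. By Lemma \ref{lem:hole}, one must either change $\gtrsim\ell^{k-1}$ values or add at least $s^k\asymp\ell^{k-1}$ points. Since $\ell^{k-1}\asymp\delta^{k/(3k-2)}n$, part (iii) is optimal.
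\end{ex}

\begin{ex}[Three squares]
Take the two-dimensional graph $X(2s,s)$, with $p_i$ the identity for $i>2$. It consists of three squares of side $s$, and $\delta=1/s^2$. The permutations $p_1^s$ and $p_2^s$ act on the squares as two different transpositions, so $p_1^sp_2^s$ and $p_2^sp_1^s$ differ at every point. For any $n\geqslant3s^2$, take as many disjoint copies as fit, and fix the remaining points. If commuting $q_1,q_2$ are within $\varepsilon$ of $p_1,p_2$, then
\[
1/2\leqslant d_H(p_1^sp_2^s,p_2^sp_1^s)\leqslant4s\varepsilon.
\]
So $\varepsilon\geqslant\delta^{1/2}/8$, however large $n$ is, and (ii) is optimal.
\end{ex}

In each example, multiplying the odd $p_i$ by a transposition affects only the constants. So the three rates are optimal for even permutations too.

\end{document}
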